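# Global pathwise well-posedness of the stochastic wave equation with multiplicative space-time white noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic solution theory for $\partial_t^2u-\partial_X^2u=f(u)+\sigma(u)\xi$ in one space dimension, where $\xi$ is space-time white noise. Outside a single null set, the equation is globally well-posed for all $\sigma\in C_b^4$, all Lipschitz $f$ and all data in $H^s\times H^{s-1}$ with $s>1/2$. The threshold $1/2$ is sharp. The solution agrees with Walsh's, and it satisfies an almost sure Wong–Zakai theorem for general space-time mollifiers. For unbounded coefficients, solutions exist until their supremum norm blows up.

## 1. Introduction

We consider

$$\partial_t^2u-\partial_X^2u=f(u)+\sigma(u)\xi,\qquad (u,\partial_tu)|_{t=0}=(\phi_0,\phi_1),\tag{1.1}$$

with $X\in\mathbb R$ or $X\in\mathbb T=\mathbb R/\mathbb Z$. The unknown takes values in $\mathbb R^d$, and $\xi$ is an $\mathbb R^{d'}$-valued space-time white noise. We write $\sigma_i$ for the columns of $\sigma$, and set $\sigma'\sigma=\sum_i(D\sigma_i)\sigma_i$ and $\mathcal H^s=H^s\times H^{s-1}$.

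### Previous results

The Itô theory of (1.1) goes back to Cairoli [Ca], Walsh [Wa] and Carmona–Nualart [CN]. Hajek [Ha] developed a Stratonovich calculus. Approximation theorems in law or in probability appear in [CF, FN, MS]. In these theories the solution is defined outside a null set that depends on the data and the coefficients.

A pathwise theory faces the following obstacle. In each of the two null directions, $u$ has regularity just below $1/2$ and $\xi$ just below $-1/2$. The product $\sigma(u)\xi$ is therefore singular in both directions at once. The best previous results are these.

- Quer-Sardanyons and Tindel [QT] solved the equation globally for noises whose sheet has Hölder exponents above $1/2$. This excludes white noise.
- Chouk and Gubinelli [CG] introduced rough sheets to go below $1/2$. They constructed integrals of functions of the sheet and left the wave equation open.
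- Chapouto, Li and Oh [CLO] proved pathwise local well-posedness, in every dimension, for white-in-time noise of spatial regularity above $-1/2$. They explain that this is the limit of one-parameter rough paths. They leave open the white noise case, already for
$$\partial_t^2u+(1-\partial_X^2)u\pm u^k=u\,\xi\tag{1.2}$$
on the circle [CLO, Remark 1.10].

For the heat equation, Hairer and Pardoux [HP] obtained a local pathwise theory and a Wong–Zakai theorem using regularity structures. For wave maps with Brownian data and no forcing, Bringmann, Lührmann and Staffilani [BLS] developed a local two-parameter theory.

### Results

Let $\Diamond_L=\{|t|+|X|\le L\}$. A *pathwise solution* solves the mild form of (1.1), with the noise integral defined as the limit of left-point Riemann sums on the dyadic null grid. It is required to lie, on each diamond, in the Banach space $\mathcal B(W)$ of Section 2. Section 5.1 gives the details.

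**Theorem 1.** There is an event $\Omega_0$ of probability one, depending only on $\xi$, such that the following holds for all $s>1/2$, all $\sigma\in C_b^4$ and all Lipschitz $f$.

**(a)** On $\Omega_0$, equation (1.1) has a unique global pathwise solution for every datum in $\mathcal H^s_{\rm loc}$. For every $L$, the solution map $\mathcal H^s(-L,L)\to C(\Diamond_L)$ is Lipschitz on bounded sets.

**(b)** For each fixed datum, this solution almost surely equals the Itô–Walsh solution.

**(c)** Let $\rho\in C_c^\infty(\mathbb R^2)$ have integral one. Put $\rho_\varepsilon=\varepsilon^{-2}\rho(\cdot/\varepsilon)$ and $\check\rho=\rho(-\cdot)$. Let $u^\varepsilon$ solve (1.1) classically with $\xi$ replaced by $\rho_\varepsilon*\xi$. Let $\bar u$ be the pathwise solution with $f$ replaced by
$$f+c_\rho\,\sigma'\sigma,\qquad c_\rho=\frac12\int_{|X|<t}(\rho*\check\rho)(t,X)\,dt\,dX .$$
On an event of probability one depending only on $\xi$ and $\rho$, for all small $\varepsilon$,
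$$\sup_{\Diamond_L}|u^\varepsilon-\bar u|\le C\varepsilon^{c(s)} .$$
Here $c(s)>0$, and the random constant $C$ is uniform over bounded sets of data.

For radial $\rho$ one has $c_\rho=1/8$. Theorem 1 rests on a deterministic result, Theorem 4, which also gives continuity with respect to the noise and a convergence rate for the Euler scheme.

**Corollary 2.** Let $X\in\mathbb T$, $s>1/2$ and $\sigma\in C^4$, and let $f$ be locally Lipschitz. On $\Omega_0$, every datum in $\mathcal H^s$ has a unique maximal pathwise solution, with lifetime $t_{\max}>0$. If $t_{\max}<\infty$, the solution is unbounded. The Lipschitz dependence on the data and statements (b) and (c) hold on compact time intervals before the lifetime of the (limiting) solution.

After rescaling the circle, this covers (1.2). The condition $s>1/2$ cannot be relaxed.

**Proposition 3.** Let $X\in\mathbb R$, $d=d'=1$ and $f=0$, and let $\sigma$ be Lipschitz with $\sigma(v)=v$ near $0$. For $\phi\in H^1(\mathbb R)$, let $u^\phi$ be the Itô–Walsh solution with data $(\phi,\phi')$. No version of $\phi\mapsto u^\phi\in C(\Diamond_1)$ is almost surely continuous at $0$ for the norm of $H^{1/2}\cap C^{1/2}$.

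### Method

White noise misses the Young regime by an arbitrarily small exponent $\eta$. On a grid of mesh $2^{-n}$, Young's estimate therefore holds with the small loss $2^{2\eta n}$. We measure a function by the *rate* at which its Riemann sums against the noise converge. Composition with $\sigma$ lowers this rate by $2\eta$.

The main observation is that integration against the noise almost *doubles* small rates. To study an integral at scale $2^{-n}$, we replace it by its Riemann sum at scale $2^{-2n}$. That sum is controlled by one explicit quadratic functional of the noise. This closes the estimates without a controlled expansion.

For global existence we rescale to squares of side $2^{-j}$. The rescaled bounds persist for a time of order $1/j$, and the harmonic series diverges.

Constructing rough solutions through discrete schemes goes back to Davie [Da]. Left-point Riemann sums and dyadic expansions are used in one-parameter pathwise integration in [AKLP, GIP]. The reduction to null coordinates is classical [Wa, QT].

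## 2. The deterministic theorem

Fix $0<\eta\le1/40$ and put $\alpha=(1-\eta)/2$ and $p=1/\alpha$. Then
$$2\alpha+\eta=1,\qquad \alpha\ge16\eta,\qquad 2^{-\alpha}\le3/4 .$$

**Grids.** Let $U=[0,1)^2$, with points $z=(x,y)$, the maximum norm and the coordinatewise order. Intervals are half-open, and $[0,z)=[0,x)\times[0,y)$. A dyadic rectangle is a product of dyadic intervals, possibly of different lengths. Let $\mathcal Q_j$ be the set of dyadic squares of side $2^{-j}$ in $U$. For $P,Q\in\mathcal Q_j$, write $P\preceq Q$ if their lower-left corners are so ordered, and put $Q^-=\bigcup_{P\preceq Q}\bar P$.

Set $x_n=2^{-n}\lfloor2^nx\rfloor$ and $z_n=(x_n,y_n)$, and define
$$\Pi_{n,n'}F(z)=F(x_n,y_{n'}),\qquad \Pi_n=\Pi_{n,n},\qquad \Delta_n=\Pi_{n+1}-\Pi_n .$$
For $I=[a,b)$ let $F(I,y)=F(b,y)-F(a,y)$. Define $F(x,J)$ in the same way, and let $F(I\times J)$ be the rectangular increment.

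**Sheets.** A *sheet* is a continuous function $\mu$ on $\bar U$ that vanishes on both axes. We identify it with the additive set function $R\mapsto\mu(R)$. For a step function $a=\sum_Va_V1_V$ on rectangles and a bounded function $g$, define the sheets
$$(a\bullet\mu)(R)=\sum_Va_V\,\mu(R\cap V),\qquad (g\bullet\lambda)(R)=\int_Rg\,dz .$$
For an $\mathbb R^{d'}$-valued sheet, the product is the matrix–vector product if $a$ is $\mathbb R^{d\times d'}$-valued, and the tensor product if $a$ is $\mathbb R^d$-valued. The derivative $\sigma'(v)$ acts on vectors as usual. It acts on $d\times d'$ matrices by $\sigma'(v)A=\sum_{b,i}\partial_b\sigma_i(v)A^{bi}$.

**Norms.** For $Q\in\mathcal Q_j$ put
$$|\mu|_Q=\sup_{R\subset Q}\frac{|\mu(R)|}{(|R|/|Q|)^\alpha}.$$
Restricting to dyadic rectangles gives an equivalent seminorm, with constants independent of $Q$. Indeed, up to an endpoint, every interval is a disjoint union of dyadic intervals with at most two of each length.

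For continuous $F$, let $\langle F\rangle_Q$ be the least $A$ such that
$$|F(z)-F(z')|\le A\,(2^j|z-z'|)^{12\eta}\quad\text{on }\bar Q$$
and such that, for all $n,n'\ge j$,
$$\sum_I\sup_y|F(I,y)|^p\le A^p,\qquad\sum_J\sup_x|F(x,J)|^p\le A^p,\qquad\sum_{I,J}|F(I\times J)|^p\le A^p .$$
Here $I$ and $J$ run over the dyadic subintervals of the sides of $Q$ of lengths $2^{-n}$ and $2^{-n'}$, and the suprema are over the closed sides. Put $\|F\|_Q=\sup_Q|F|+\langle F\rangle_Q$. Note that $\|F\|_Q\le\|F\|_U$.

Given a sheet $W$, let $\mathcal B(W)$ be the Banach space of $\mathbb R^d$-valued functions with
$$\|F\|_{\mathcal B(W)}=\|F\|_U+\sup_{n\ge0}2^{12\eta n}|\Delta_nF\bullet W|_U<\infty .$$

**The noise.** Let $L_n(z)=[0,z_{n+1})\setminus[0,z_n)$. For dyadic rectangles $R',R$ put
$$E_n(R',R)=\{(z',z)\in R'\times R:\ z'\in L_n(z)\}.$$
This set is a finite union of products of rectangles, so $W^{\otimes2}=W\otimes W$ is defined on it by a finite sum. Write $\operatorname{Log}v=\log_2(2/v)$.

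**Definition.** Let $W$ be an $\mathbb R^{d'}$-valued sheet and $\kappa(z',z)$ a measurable scalar kernel on $\{z'\le z\}$. The pair $(W,\kappa)$ is *$K$-regular* if $|\kappa|\le K\varepsilon^{-2}1_{|z-z'|\le\varepsilon}$ for some $\varepsilon>0$, and
$$|W(R)|\le K\big(|R|\operatorname{Log}|R|\big)^{1/2},\qquad |\mathbb W(E)|\le K|E|^{1/2}\operatorname{Log}|E|\tag{2.1}$$
for all dyadic rectangles $R$ and all nonempty sets $E=E_n(R',R)$. Here
$$\mathbb W(E)=W^{\otimes2}(E)-\mathrm{Id}\int_E\kappa .$$
We call $W$ *$K$-regular* if $(W,0)$ is. Nonzero kernels are needed only for Theorem 1(c).

Assume that $\|\sigma\|_{C_b^4}\le M$. Assume also that $f(z,v)$ is measurable, $M$-Lipschitz in $v$, and satisfies $|f(z,0)|\le M$. We abbreviate $f(z,u(z))$ to $f(u)$.

**Theorem 4.** Let $W$ be $K$-regular.

1. For every $u\in\mathcal B(W)$, the sheets $\Pi_n\sigma(u)\bullet W$ converge in $|\cdot|_U$. Denote the limit by $\int\sigma(u)\,dW$.
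2. For every $h\in\mathcal B(W)$ there is a unique $u\in\mathcal B(W)$ with
$$u=h+f(u)\bullet\lambda+\int\sigma(u)\,dW\quad\text{on }\bar U.\tag{2.2}$$
The map $h\mapsto u$ is Lipschitz on bounded subsets of $\mathcal B(W)$.
3. Let $\|h\|_{\mathcal B(W)}\le M$. The Euler approximations
$$u^{(N)}=h+f(u^{(N)})\bullet\lambda+\Pi_N\sigma(u^{(N)})\bullet W$$
satisfy $\|u-u^{(N)}\|_U\le C2^{-2\eta N}$ for $N\ge N_0$.
4. If also $\tilde W$ is $K$-regular and $\|h\|_{\mathcal B(\tilde W)}\le M$, the corresponding solution satisfies $\|u-\tilde u\|_U\le C\sup|W-\tilde W|^{\eta/12}$.

Here and in Sections 3 and 4, constants depend only on $\eta,K,M,d,d'$. In particular, they never depend on the grid levels or on $\varepsilon$.

## 3. Three estimates

Throughout, $Q\in\mathcal Q_j$ and $n\ge j$, and we write
$$\delta=2^{j-n},\qquad \beta_j=(1+j)2^{-j}.$$
Since $2\alpha+\eta=1$, Hölder's inequality gives, for $w_i\ge0$,
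$$\sum_{i=1}^\nu|a_i|\,w_i^\alpha\le\nu^\eta\,\|a\|_{\ell^p}\Big(\sum_iw_i\Big)^\alpha.\tag{3.1}$$
Suppose that $a$ takes the values $a_V$ on a partition of $Q$ into $\nu$ rectangles. Taking $w_V=|R\cap V|/|Q|$, we obtain
$$|a\bullet\mu|_Q\le C\nu^\eta\|(a_V)\|_{\ell^p}|\mu|_Q.\tag{3.2}$$

For $n',n''\ge j$, telescoping in each variable gives
$$\Pi_{n',n''}F=\sum_{r=0}^{n'-j}\sum_{q=0}^{n''-j}F^{r,q}\quad\text{on }Q.\tag{3.3}$$
The function $F^{r,q}$ is constant on each of the $2^{r+q}$ dyadic rectangles of size $2^{-j-r}\times2^{-j-q}$. The term $F^{0,0}$ is the value of $F$ at the lower-left corner of $Q$. Every other $F^{r,q}$ has values that are zero or increments of $F$ over distinct dyadic intervals or rectangles of that size. These values have $\ell^p$ norm at most $\langle F\rangle_Q$.

**Lemma 5.** For $j\le n',n''\le n+1$,
$$|\Pi_{n',n''}F\bullet\mu|_Q\le C\delta^{-2\eta}\|F\|_Q|\mu|_Q,\qquad |\Delta_nF\bullet\mu|_Q\le C\delta^{-2\eta}\langle F\rangle_Q|\mu|_Q .$$
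Moreover,
$$|\Delta_n(g\bullet\lambda)\bullet\mu|_Q\le C\delta^\alpha\,2^{-j}\sup_{Q^-}|g|\;|\mu|_Q .$$

*Proof.* Apply (3.2) to each term of (3.3) and sum the factors $2^{(r+q)\eta}$. Only terms with $\max(r,q)=n+1-j$ occur in $\Delta_nF$. This proves the first two bounds.

If $F=g\bullet\lambda$ and $(r,q)\neq(0,0)$, then $|F^{r,q}|\le2^{-j-r-q}\sup_{Q^-}|g|$. By (3.2), this term contributes at most $C2^{-j}2^{-(r+q)\alpha}\sup_{Q^-}|g|\,|\mu|_Q$. Now sum over $\max(r,q)=n+1-j$. ∎

Define the Taylor remainder
$$T_n(u)=\Delta_n\sigma(u)-\big(\Pi_{n,n+1}\sigma'(u)\big)\Delta_nu .$$

**Lemma 6.** Let $\langle u\rangle_Q,\langle\tilde u\rangle_Q\le M'$, and let $G$ be $\sigma$ or $\sigma'$. With constants depending also on $M'$,
$$\|G(u)\|_Q\le C,\qquad |T_n(u)\bullet W|_Q\le C\delta^{10\eta}|W|_Q .$$
The differences $G(u)-G(\tilde u)$ and $T_n(u)-T_n(\tilde u)$ satisfy the same bounds multiplied by $\|u-\tilde u\|_Q$.

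*Proof.* The product rule for increments gives $\|FF'\|_Q\le C\|F\|_Q\|F'\|_Q$. For any $G\in C_b^2$,
$$|G(u)(I\times J)|\le C|u(I\times J)|+C\sup_y|u(I,y)|\,\sup_x|u(x,J)| .$$
The remaining parts of $\langle G(u)\rangle_Q$ are bounded using the Lipschitz property. Hence $\|G(u)\|_Q\le C$. For $G\in C_b^3$, the difference bound follows from
$$G(u)-G(\tilde u)=\int_0^1G'\big(\tilde u+\zeta(u-\tilde u)\big)\,d\zeta\;(u-\tilde u).$$

Next put
$$\mathcal R(v,w)=\sigma(w)-\sigma(v)-\sigma'(v)(w-v)=H(v,w)[w-v,w-v],$$
where $H(v,w)=\int_0^1(1-\zeta)\sigma''(v+\zeta(w-v))\,d\zeta$ belongs to $C_b^2$. Then
$$T_n(u)=\mathcal R\big(u(x_n,y_{n+1}),u(x_{n+1},y_{n+1})\big)-\mathcal R\big(u(x_n,y_{n+1}),u(x_n,y_n)\big).$$
Each term involves an increment in only one direction. We treat the first; the second is treated in the same way with the variables exchanged.

The first term vanishes if $x_{n+1}=x_n$. Otherwise let $I=[x_n,x_{n+1})$. The term then equals $\psi_I(y_{n+1})$, where
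$$\psi_I(y)=H_I(y)[u(I,y),u(I,y)],\qquad H_I(y)=H\big(u(x_n,y),u(x_{n+1},y)\big).$$
We have $|H_I|\le C$, $|H_I(J)|\le C\sup_x|u(x,J)|$ and $|u(I,y)|\le C\delta^{12\eta}$. Therefore
$$|\psi_I|\le C\delta^{12\eta}\sup_y|u(I,y)|,$$
$$|\psi_I(J)|\le C\delta^{12\eta}\Big(|u(I\times J)|+\sup_y|u(I,y)|\sup_x|u(x,J)|\Big).$$
Telescope $\psi_I(y_{n+1})$ in $y$ only. The $q$-th term, for $0\le q\le n+1-j$, is a step function on $2^{n+1-j+q}$ rectangles. Its values have $\ell^p$ norm at most $C\delta^{12\eta}$. Summing (3.2) gives $C\delta^{12\eta-2\eta}|W|_Q$.

For the difference, note that $\psi_I$ is trilinear in $H_I$ and the two increments. Also $|H_I-\tilde H_I|\le C\sup_Q|u-\tilde u|$ and
$$|(H_I-\tilde H_I)(J)|\le C\sup_x|(u-\tilde u)(x,J)|+C\sup_Q|u-\tilde u|\,\sup_x\big(|u(x,J)|+|\tilde u(x,J)|\big).$$
Changing one factor at a time gives the same estimate multiplied by $\|u-\tilde u\|_Q$. ∎

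The next lemma is the only place where the second bound in (2.1) is used. For a matrix-valued $F$ and $m\ge j$, put
$$B_{n,m}(F)=\Delta_n(\Pi_mF\bullet W)\bullet W-\Big(\int_{L_n(\cdot)}\Pi_mF(z')\,\kappa(z',\cdot)\,dz'\Big)\bullet\lambda .$$

**Lemma 7.** If $(W,\kappa)$ is $K$-regular, then $|W|_Q\le C\beta_j$ and
$$|B_{n,m}(F)|_Q\le C\beta_j\,\delta^\alpha\,2^{2\eta(m-j)}\max_{P\preceq Q}\|F\|_P .$$

*Proof.* Since $\alpha<1/2$, (2.1) gives $|W|_Q\le C2^{-j}\sqrt{1+j}$. For $P\in\mathcal Q_j$, $R'\subset P$ and $R\subset Q$, it also gives
$$|\mathbb W(E_n(R',R))|\le C(1+j)4^{-j}\big(16^j|E_n(R',R)|\big)^\alpha.\tag{3.4}$$

Fix a dyadic rectangle $R\subset Q$, and expand $\Pi_mF$ by (3.3) on each $P\preceq Q$. Then
$$B_{n,m}(F)(R)=\sum_{P\preceq Q}\ \sum_{r,q=0}^{m-j}\ \sum_{R'}F^{r,q}|_{R'}\ \mathbb W(E_n(R',R)),$$
where $R'$ runs over the $2^{r+q}$ rectangles of level $(r,q)$ in $P$. For $z\in Q$ we have $|L_n(z)\cap P|\le\delta4^{-j}$, so
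$$\sum_{R'}16^j|E_n(R',R)|\le\delta\,|R|/|Q| .$$
By (3.1) and (3.4), the innermost sum is at most
$$C(1+j)4^{-j}\,2^{(r+q)\eta}\,\|F\|_P\,(\delta|R|/|Q|)^\alpha .$$
It vanishes unless $P$ lies in the row or column of $Q$. There are at most $2^{j+1}$ such squares. Summing over $P$, $r$ and $q$ proves the lemma. ∎

## 4. Proof of the deterministic theorem

### 4.1 The scheme

Let $(W,\kappa)$ be $K$-regular. Define
$$c_n(z)=\int_{[0,z)\setminus[0,z_n)}\kappa(z',z)\,dz',\qquad g_n(u)=f(u)+c_n\,(\sigma'\sigma)(u),$$
$$S_n(u)=\Pi_n\sigma(u)\bullet W+g_n(u)\bullet\lambda,\qquad D_n(u)=S_{n+1}(u)-S_n(u).$$
Note that $|c_n|\le K$ and $c_n(z)-c_{n+1}(z)=\int_{L_n(z)}\kappa(z',z)\,dz'$. We study
$$u=h+S_N(u),\tag{4.1}$$
which is the Euler scheme when $\kappa=0$.

For continuous $h$, equation (4.1) has a unique continuous solution. To see this, proceed through $\mathcal Q_N$ in increasing order. On each square the noise term is determined by the preceding squares, and what remains is a Volterra equation with Lipschitz nonlinearity. The same argument shows that, if $(\sigma,f)$ is replaced by $(\zeta\sigma,\zeta f)$, the solution depends continuously on $\zeta\in[0,1]$ in the supremum norm.

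We shall use two rates, $\theta\in\{6\eta,12\eta\}$. Put $\gamma=\theta-2\eta$. In both cases
$$2\gamma-2\eta\ge\theta.\tag{4.2}$$
Until Section 4.4 we assume that
$$\|h\|_{\theta,N}:=\|h\|_U+\max_{n<N}2^{\theta n}|\Delta_nh\bullet W|_U\le M .$$

For a sheet $\mu$ and $Q\in\mathcal Q_j$, let $[\mu]_Q$ be the maximum of $|\mu|_Q$ and the horizontal and vertical seminorms
$$\sup\frac{|\mu(I,y)|}{(2^j|I|)^\alpha},\qquad\sup\frac{|\mu(x,J)|}{(2^j|J|)^\alpha},$$
taken over all segments in $\bar Q$. The definitions give three facts.

- **(P1)** $\langle\mu\rangle_Q\le2[\mu]_Q$.
- **(P2)** $[\mu]_{Q'}\le\frac34[\mu]_Q$ if $Q'\in\mathcal Q_{j+1}$ and $Q'\subset Q$.
- **(P3)** The horizontal seminorm on $Q$ is at most $|\mu|_Q$ plus the horizontal seminorm on the square directly below (zero if there is none). The same holds for the vertical seminorm and the square to the left. Both $[\mu]_Q$ and $\sup_Q|\mu|$ are at most $\sum_{P\preceq Q}|\mu|_P$.

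For the solution $u$ of (4.1), $j\le N$ and $Q\in\mathcal Q_j$, define
$$\mathsf a(Q)=\max\Big\{[S_N(u)]_Q,\ \max_{j\le n<N}2^{(n-j)\gamma}[D_n(u)]_Q\Big\}.$$
Define $\mathsf b(Q)$ in the same way, with $|\cdot|_Q$ in place of $[\cdot]_Q$.

Let $\tilde u$ be a second solution, with datum $\tilde h$ satisfying $\|\tilde h\|_{\theta,N}\le M$. Define $\bar{\mathsf b}(Q)$ like $\mathsf b(Q)$, using $S_N(u)-S_N(\tilde u)$ and $D_n(u)-D_n(\tilde u)$. Put
$$Z(Q)=\|h-\tilde h\|_{\theta,N}+\sum_{P\preceq Q}\bar{\mathsf b}(P).$$

### 4.2 The estimate on one square

**Lemma 8.** Suppose that $\mathsf a(P)\le2$ for all $P\preceq Q$. Then
$$\mathsf b(Q)\le C_1\beta_j .$$
If $\tilde u$ satisfies the same hypothesis, then
$$\bar{\mathsf b}(Q)\le C_1\beta_jZ(Q).$$
If $\kappa=0$, then under the respective hypotheses we also have, for $j\le n<N$,
$$|\Delta_nu\bullet W|_Q\le C\delta^\theta,\qquad|\Delta_n(u-\tilde u)\bullet W|_Q\le C\delta^\theta Z(Q).$$

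*Proof.* Fix $j\le n<N$ and let $m=\min(2n-j,N)$.

*Step 1: basic bounds.* We claim that
$$\begin{gathered}
\max_{P\preceq Q}\big(\|\sigma(u)\|_P+\|\sigma'(u)\|_P\big)\le C,\qquad |T_n(u)\bullet W|_Q\le C\beta_j\delta^{10\eta},\\
\sup_{n'}\sup_{Q^-}|g_{n'}(u)|\le C2^j,\qquad [S_N(u)-S_m(u)]_Q\le C\delta^{2\gamma},\qquad|\Delta_nh\bullet W|_Q\le C2^{-j}\delta^\theta .
\end{gathered}\tag{4.3}$$
By (P1), $\langle u\rangle_P\le M+4$ for $P\preceq Q$. Lemmas 6 and 7 give the first two bounds.

The sheet $S_N(u)$ vanishes at $x=0$ and changes horizontally by at most $2$ in each square of $Q^-$. Hence $|u|\le M+2^{j+1}$ on $Q^-$, which gives the third bound.

The fourth is trivial if $m=N$. Otherwise $m-j=2(n-j)$, and we sum $[D_{n'}(u)]_Q\le2\cdot2^{-(n'-j)\gamma}$ over $m\le n'<N$. Finally,
$$|\Delta_nh\bullet W|_Q\le M\,2^{-2\alpha j}2^{-\theta n}\le M2^{-j}\delta^\theta,$$
because $2\alpha+\theta\ge1$.

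*Step 2: integration improves the rate.* Put
$$A_n=\Delta_nu\bullet W-\Big(\int_{L_n(\cdot)}\Pi_m\sigma(u)(z')\,\kappa(z',\cdot)\,dz'\Big)\bullet\lambda .$$
Inserting $u=h+S_m(u)+(S_N(u)-S_m(u))$ gives
$$A_n=\Delta_nh\bullet W+B_{n,m}(\sigma(u))+\Delta_n\big(g_m(u)\bullet\lambda\big)\bullet W+\Delta_n\big(S_N(u)-S_m(u)\big)\bullet W .$$
By (4.3), (P1) and Lemmas 5 and 7,
$$|A_n|_Q\le C\beta_j\big(\delta^\theta+\delta^{\alpha-4\eta}+\delta^\alpha+\delta^{2\gamma-2\eta}\big)\le C\beta_j\delta^\theta.\tag{4.4}$$
The last inequality uses (4.2) and $\alpha\ge16\eta$. If $\kappa=0$, then $A_n=\Delta_nu\bullet W$.

*Step 3: composition.* By the definitions,
$$D_n(u)=\Pi_{n,n+1}\sigma'(u)\bullet A_n+T_n(u)\bullet W+e_n\bullet\lambda,\tag{4.5}$$
where
$$e_n(z)=\int_{L_n(z)}\Big(\sigma'(u(x_n,y_{n+1}))\,\sigma(u(z'_m))-(\sigma'\sigma)(u(z))\Big)\kappa(z',z)\,dz' .$$
For any $F$ and any two points $w,w'\in Q^-$,
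$$|F(w)-F(w')|\le C(2^j|w-w'|)^{12\eta}\max_{P\preceq Q}\|F\|_P .$$
On the support of $\kappa$, the points appearing in $e_n(z)$ are within distance $\varepsilon+2^{-n}$ of $z$. Moreover $\int_{L_n(z)}|\kappa|\,dz'\le C\min(1,2^{-n}/\varepsilon)$. Thus, on $Q$,
$$|e_n|\le C\big(2^j(\varepsilon+2^{-n})\big)^{12\eta}\min(1,2^{-n}/\varepsilon)\le C\delta^{12\eta},$$
and so $|e_n\bullet\lambda|_Q\le C4^{-j}\delta^{12\eta}$.

Lemma 5 and (4.3)–(4.5) now give $|D_n(u)|_Q\le C\beta_j\delta^{\gamma}$. Also
$$|S_j(u)|_Q\le C|W|_Q+C4^{-j}2^j\le C\beta_j .$$
Since $S_N=S_j+\sum_{j\le n<N}D_n$, we conclude that $\mathsf b(Q)\le C_1\beta_j$.

*Step 4: differences.* By (P1) and (P3), for $P\preceq Q$ and $j\le n'<N$,
$$\|u-\tilde u\|_P\le CZ(Q),\qquad[D_{n'}(u)-D_{n'}(\tilde u)]_Q\le2^{-(n'-j)\gamma}Z(Q).$$
Use Lemma 6 and the Lipschitz property of $g_{n'}$. For each object in (4.3), the difference between its values for $u$ and $\tilde u$ obeys the same bound multiplied by $Z(Q)$.

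The sheets $A_n$ and $S_j(u)$ are linear in these objects. The first term of (4.5) is bilinear in $\sigma'(u)$ and $A_n$, and $e_n$ is bilinear in $\sigma'(u)$ and $\sigma(u)$. Changing one factor at a time in Steps 2 and 3 gives the same bounds multiplied by $Z(Q)$. ∎

### 4.3 Global bounds and stability

**Proposition 9.** There are $N_0$ and $C$ such that, for all $N\ge N_0$ and $N_0\le n<N$,
$$\|u\|_U\le C,\qquad|D_n(u)|_U\le C2^{-\gamma n},\qquad\|u-\tilde u\|_U\le C\|h-\tilde h\|_{\theta,N}.$$
If $\kappa=0$, then also $\|u\|_{\theta,N}\le C$ and $\|u-\tilde u\|_{\theta,N}\le C\|h-\tilde h\|_{\theta,N}$.

*Proof.* Choose $j_0$ such that $C_1\beta_j\le1/8$ for all $j\ge j_0$, and put
$$\tau_j=\frac1{8C_1(1+j)} .$$
Since $\sum\tau_j=\infty$, we can choose $N_0$ with $\sum_{j=j_0}^{N_0}\tau_j\ge2$. Let $N\ge N_0$, and let $\mathsf t(Q)\in[0,2)$ be the sum of the coordinates of the lower-left corner of $Q$. We treat the equations with coefficients $(\zeta\sigma,\zeta f)$, $0\le\zeta\le1$, simultaneously. Lemma 8 applies to all of them with the same constant.

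**Claim.** Let $j_0\le j\le N_0$ and $t_*\ge0$. Suppose that $\mathsf a(P)\le3/4$ for all $\zeta$ and all $P\in\mathcal Q_j$ with $\mathsf t(P)<t_*$. Then $\mathsf a(Q)\le1$ for all $\zeta$ and all $Q\in\mathcal Q_j$ with $\mathsf t(Q)<t_*+\tau_j$.

Call $Q$ *new* if $t_*\le\mathsf t(Q)<t_*+\tau_j$. A row or column contains at most $2^j\tau_j+1$ new squares, and
$$(2^j\tau_j+1)\,C_1\beta_j\le\tfrac14.\tag{4.6}$$
By (P3), a new square satisfies
$$\mathsf a(Q)\le\tfrac34+\max\Big(\sum_{\rm column}\mathsf b(P),\ \sum_{\rm row}\mathsf b(P)\Big),\tag{4.7}$$
where the sums run over the new squares $P\preceq Q$ in the column and the row of $Q$.

We prove by induction on $\mathsf t(Q)$ that every new square satisfies $\mathsf b(Q)\le C_1\beta_j$ and $\mathsf a(Q)\le1$, for all $\zeta$. The induction hypothesis, (4.6) and (4.7) give $\mathsf a(Q)\le1+\mathsf b(Q)$. Lemma 8 therefore yields
$$\mathsf b(Q)\le1\quad\Longrightarrow\quad\mathsf b(Q)\le C_1\beta_j\le\tfrac18 .$$
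Because $N$ is finite, $\mathsf b(Q)$ is continuous in $\zeta$, and it vanishes at $\zeta=0$. Hence $\mathsf b(Q)\le C_1\beta_j$ for all $\zeta$. Then (4.6) and (4.7) give $\mathsf a(Q)\le1$. This proves the Claim.

The hypothesis of the Claim is empty for $j=j_0$ and $t_*=0$. By (P2), its conclusion at level $j$ implies its hypothesis at level $j+1$, with $t_*$ replaced by $t_*+\tau_j$. Iterating, we find $\mathsf a(Q)\le1$ for every $Q\in\mathcal Q_{N_0}$.

Now fix $j=N_0$ and $\zeta=1$. Every sheet satisfies
$$\|\mu\|_U\le3|\mu|_U\le C\sum_{Q\in\mathcal Q_{N_0}}|\mu|_Q ,$$
which gives the first two bounds of the proposition.

Lemma 8 now applies to $u$ and $\tilde u$ on every square, so $\bar{\mathsf b}(Q)\le Z(Q)/8$. Absorbing the term $P=Q$ gives
$$\bar{\mathsf b}(Q)\le\|h-\tilde h\|_{\theta,N}+\sum_{P\preceq Q,\ P\ne Q}\bar{\mathsf b}(P).$$
Induction over the $4^{N_0}$ squares yields $Z(Q)\le C\|h-\tilde h\|_{\theta,N}$ for all $Q$. This proves the third bound.

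For $\kappa=0$, the remaining bounds follow from the last part of Lemma 8 when $n\ge N_0$, and from Lemma 5 when $n<N_0$. ∎

### 4.4 Passing to the limit

**Proposition 10.** Let $(W,\kappa)$ be $K$-regular and $\|h\|_{\mathcal B(W)}\le M$. The solutions $u^{(N)}$ of (4.1) converge to a function $u$ with $\|u\|_U\le C$. After increasing $N_0$, we have for $N\ge N_0$
$$\|u-u^{(N)}\|_U\le C2^{-2\eta N},\qquad|u-h-S_N(u)|_U\le C2^{-10\eta N}.\tag{4.8}$$
Moreover, suppose that $v$ is continuous and that its residual $\mathsf r=v-h-S_N(v)$ is a sheet with $2^{8\eta N}|\mathsf r|_U\le1$. Then
$$\|v-u\|_U\le C\big(2^{8\eta N}|\mathsf r|_U+2^{-2\eta N}\big).\tag{4.9}$$

*Proof.* Such a $v$ solves (4.1) with datum $h+\mathsf r$. By Lemma 5,
$$\|\mathsf r\|_{6\eta,N}\le C2^{8\eta N}|\mathsf r|_U\le C .$$
Proposition 9, with $\theta=6\eta$ and a larger $M$, gives
$$\|v-u^{(N)}\|_U\le C2^{8\eta N}|\mathsf r|_U.\tag{4.10}$$

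Take $v=u^{(N')}$ with $N'>N$. Its residual is $\sum_{N\le n<N'}D_n(u^{(N')})$. By Proposition 9 with $\theta=12\eta$, this has norm at most $C2^{-10\eta N}$. For large $N$, (4.10) applies and gives $\|u^{(N')}-u^{(N)}\|_U\le C2^{-2\eta N}$.

The sequence therefore converges. All our norms are lower semicontinuous under uniform convergence, so letting $N'\to\infty$ gives (4.8). Together with (4.10), this gives (4.9). ∎

We can now compare two noises. Let $u$ be the limit for $(W,0)$ and drift $f$. Let $\tilde u$ be the limit for $(\tilde W,\tilde\kappa)$ and drift $\tilde f$, with the same $h$ and $\sigma$. Assume the hypotheses of Proposition 10 for both. The residual of $\tilde u$ in the first scheme is
$$\big(\tilde u-h-\tilde S_N(\tilde u)\big)+\Pi_N\sigma(\tilde u)\bullet(\tilde W-W)+\big(\tilde g_N(\tilde u)-f(\tilde u)\big)\bullet\lambda .$$
Interpolating between the supremum norm and the first bound in (2.1) gives $|W-\tilde W|_U\le C\sup|W-\tilde W|^{\eta/2}$. By Cauchy–Schwarz, $|g\bullet\lambda|_U\le\|g\|_{L^2}$. Hence (4.8), (4.9) and Lemmas 5 and 6 yield
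$$\|u-\tilde u\|_U\le C\Big(2^{-2\eta N}+2^{10\eta N}\sup|W-\tilde W|^{\eta/2}+2^{8\eta N}\|\tilde g_N(\tilde u)-f(\tilde u)\|_{L^2}\Big).\tag{4.11}$$
This holds for every $N\ge0$. Indeed, if $N<N_0$ or the residual is too large for (4.9), it follows from $\|u\|_U+\|\tilde u\|_U\le C$.

*Proof of Theorem 4.* For $u\in\mathcal B(W)$, write
$$\Delta_n\sigma(u)\bullet W=\Pi_{n,n+1}\sigma'(u)\bullet(\Delta_nu\bullet W)+T_n(u)\bullet W .$$
By Lemmas 5 and 6, this is $O(2^{-10\eta n})$ in $|\cdot|_U$. Part 1 follows.

Let $u$ be the limit in Proposition 10 with $\kappa=0$. Letting $N\to\infty$ in the last assertion of Proposition 9, with $\theta=12\eta$, shows that $u\in\mathcal B(W)$ and gives the Lipschitz bound. By (4.8), $u$ solves (2.2) and part 3 holds.

If $v\in\mathcal B(W)$ is any solution, its residual at level $N$ is $O(2^{-10\eta N})$ by the first paragraph. So $v=u$ by (4.9), which completes part 2.

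For part 4, the last term of (4.11) vanishes. Choose $N$ with $2^{-12\eta N}$ comparable to $\min(1,\sup|W-\tilde W|^{\eta/2})$. ∎

## 5. White noise

### 5.1 Null coordinates

By finite propagation speed it suffices to take $L=2^k$ with $k\ge0$. Parametrize $\Diamond_L$ by
$$\Phi(x,y)=(t,X)=\big(L(x+y-1),\,L(x-y)\big).$$
The Jacobian is $2L^2$. Put $\chi=1_{\{x+y>1\}}$. The backward light cone of $\Phi(z)$ in $\{t>0\}$ is, up to its boundary, the image of $[0,z)\cap\{\chi=1\}$.

The mild form of (1.1) is therefore (2.2), with drift $L^2\chi(z)f(v)$ and
$$W(R)=\tfrac12\,\xi\big(\Phi(R)\cap\{t>0\}\big),\qquad h(x,y)=\phi(x)+\psi(y).$$
Here $h$ is the free wave with the given data, and all solutions are extended by $h$ to $t<0$. On the circle we extend the noise and the data periodically. By d'Alembert's formula,
$$\|\phi\|_{H^s(0,1)}+\|\psi\|_{H^s(0,1)}\le C_L\|(\phi_0,\phi_1)\|_{\mathcal H^s(-L,L)} .$$

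Given $s>1/2$, choose $\eta\le1/40$ with $s\ge\frac12+13\eta$. A *pathwise solution* is a function that solves (2.2) in $\mathcal B(W)$ on each of these diamonds.

**Lemma 11.** If $|W|_U<\infty$, then
$$\|h\|_{\mathcal B(W)}\le C(1+|W|_U)\big(\|\phi\|_{H^s}+\|\psi\|_{H^s}\big).$$

*Proof.* We may take $s=\frac12+13\eta<1$. The scaled Sobolev inequality on an interval $I$ reads
$$|\phi(I)|^2\le C|I|^{26\eta}\iint_{I\times I}\frac{|\phi(a)-\phi(b)|^2}{|a-b|^{1+2s}}\,da\,db .$$
So $\phi\in C^{13\eta}$, and its increments over the dyadic intervals of length $2^{-n}$ have $\ell^2$ norm at most $C2^{-13\eta n}\|\phi\|_{H^s}$. Since $p>2$, this bounds $\|\phi\|_U$. Applying (3.2) to $2^{n+1}$ vertical strips gives
$$|\Delta_n\phi\bullet W|_U\le C2^{-12\eta n}\|\phi\|_{H^s}|W|_U .$$
The same argument applies to $\psi$. ∎

### 5.2 Regularity of the noise

Define $W^\varepsilon$ like $W$, with $\rho_\varepsilon*\xi$ in place of $\xi$, and put
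$$\kappa^\varepsilon(z',z)=L^4\chi(z')\chi(z)\,(\rho_\varepsilon*\check\rho_\varepsilon)\big(\Phi(z)-\Phi(z')\big).$$
Set $(W^0,\kappa^0)=(W,0)$. Fix a small $\varepsilon_0>0$ depending on the support of $\rho$.

**Proposition 12.** Almost surely there is $K<\infty$ such that, for all $\varepsilon\in[0,\varepsilon_0]$, the pair $(W^\varepsilon,\kappa^\varepsilon)$ is $K$-regular and $\sup|W^\varepsilon-W|\le K\varepsilon^{1/4}$.

*Proof.* The condition on the kernel is clear, with a constant multiple of $\varepsilon$ as the radius.

We have $W^\varepsilon(R)=\xi(\mathcal T_\varepsilon1_R)$. The operator $\mathcal T_\varepsilon$ multiplies by $\chi/2$, changes variables, convolves with $\check\rho_\varepsilon$ if $\varepsilon>0$, and periodizes in the case of the circle. It is bounded on $L^2$, uniformly in $\varepsilon$.

Translating a triangle in $\Diamond_L$ by $w$ changes its indicator by $O(|w|^{1/2})$ in $L^2$. Hence
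$$\|W^\varepsilon(z)-W^{\varepsilon'}(z')\|_{L^2(\Omega)}\le C\big(|\varepsilon-\varepsilon'|+|z-z'|\big)^{1/2}.$$
By Gaussianity and Kolmogorov's criterion, $(\varepsilon,z)\mapsto W^\varepsilon(z)$ is $1/4$-Hölder, with a constant that has all moments. This proves the last assertion.

Let $E=E_n(R',R)$ be nonempty. We check that $\mathbb W^\varepsilon(E)$ is centred.

- For $\varepsilon>0$, the kernel $\kappa^\varepsilon\,\mathrm{Id}$ is the covariance of the density of $W^\varepsilon$ on $\{z'\le z\}$. On the circle, periodic images do not contribute: causally ordered points with $|t-t'|\le C\varepsilon$ also have $|X-X'|\le C\varepsilon$.
- For $\varepsilon=0$, the set $L_n(z)$ lies at earlier times than the square of $\mathcal Q_{n+1}$ containing $z$. The corresponding increments of $W$ are independent.

Thus each entry of $\mathbb W^\varepsilon(E)$ is a double Wiener integral with kernel $(\mathcal T_\varepsilon\otimes\mathcal T_\varepsilon)1_E$. Its variance is at most $C|E|$. The exponential tail bound in the second Wiener chaos [Ja, Theorem 6.7] gives
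$$\mathbb P\big(|\mathbb W^\varepsilon(E)|>a|E|^{1/2}\big)\le Ce^{-ca}.\tag{5.1}$$

Put $q=n+1+\log_2(1/|R|)+\log_2(1/|R'|)$. At most $2^{Cq}$ triples $(n,R',R)$ have a given value of $q$. The set $E$ is a union of dyadic four-dimensional cubes of side $2^{-q}$, so $|E|\ge2^{-4q}$. Also $|E|\le\min(2^{-n},|R||R'|)$, so $\operatorname{Log}|E|\ge q/2$.

Apply (5.1) with $a=Aq$, for a large constant $A$, and use Borel–Cantelli. Almost surely there is $K'<\infty$ such that
$$|\mathbb W^\varepsilon(E)|\le K'q|E|^{1/2}$$
for all such $E$ and all $\varepsilon\in2^{-24q}\mathbb Z\cap[0,\varepsilon_0]$. If $|\varepsilon-\varepsilon'|\le2^{-24q}$, the Hölder bound gives, with a finite random $K''$,
$$|\mathbb W^\varepsilon(E)-\mathbb W^{\varepsilon'}(E)|\le K''2^{4q}|\varepsilon-\varepsilon'|^{1/4}\le K''|E|^{1/2}.$$
This proves the second bound in (2.1) for all $\varepsilon$.

The first bound follows by the same argument, with $q=\operatorname{Log}|R|$ and the Gaussian estimate $\mathbb P\big(|W^\varepsilon(R)|>(Aq|R|)^{1/2}\big)\le Ce^{-cAq}$. ∎

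### 5.3 Proof of Theorem 1

Let $\Omega_0$ be the event that, for every $L=2^k$, the sheet $W$ is $K$-regular for some $K$. It has probability one by Proposition 12. It does not involve $\eta$, $f$, $\sigma$ or the data.

**(a)** Apply Theorem 4 and Lemma 11 on each diamond. For $N\ge1$, the grid of level $N$ is $\{t\pm X\in2^{1-N}L\mathbb Z\}$. Euler schemes with the same physical mesh therefore agree on nested diamonds, and so do their limits. On the circle, the schemes with small mesh are periodic, so the limit is periodic. The schemes do not involve $\eta$, so the solution does not depend on its choice.

**(b)** Let $v$ be the Itô–Walsh solution. It is the unique continuous adapted mild solution with locally bounded moments of all orders [Wa, CN]. Since $h\in C^{12\eta}$, the Burkholder–Davis–Gundy inequality gives
$$\|v(z)-v(z')\|_{L^q(\Omega)}\le C_q|z-z'|^{12\eta},\qquad 2\le q<\infty .$$
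The lower-left corner of a square is its earliest point. So $\Pi_N\sigma(v)$ is adapted, and its Walsh integral is $\Pi_N\sigma(v)\bullet W$. The residual of $v$ is therefore the Walsh integral
$$\mathsf r_N(R)=\int_R\big(\sigma(v)-\Pi_N\sigma(v)\big)\,dW .$$
The same inequality gives $\|\mathsf r_N(R)\|_{L^q(\Omega)}\le C_q2^{-12\eta N}|R|^{1/2}$. For $q>2/\eta$,
$$\mathbb E|\mathsf r_N|_U^q\le C2^{-12\eta Nq}\sum_{R\text{ dyadic}}|R|^{\eta q/2}\le C2^{-12\eta Nq}.$$
Hence $2^{8\eta N}|\mathsf r_N|_U\to0$ almost surely, and (4.9) gives $v=u$.

**(c)** By Proposition 12 and Lemma 11, Proposition 10 applies to $(W^\varepsilon,\kappa^\varepsilon)$ with drift $L^2\chi f$, with constants independent of $\varepsilon$. For fixed $\varepsilon>0$, the sheet $W^\varepsilon$ has a bounded density, and $c_N\to0$ uniformly as $N\to\infty$. By (4.8), the limit in Proposition 10 solves the classical Volterra equation. So it equals $u^\varepsilon$.

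If $z$ is at distance more than $C\varepsilon$ from the grid lines of level $N$ and from $\{t=0\}$, then
$$c_N(z)=\frac{L^4}{2L^2}\,\chi(z)\int_{|X|<t}\rho*\check\rho=L^2c_\rho\,\chi(z).$$
The excluded set has area at most $C2^N\varepsilon$, and $c_N$ is bounded. Apply (4.11) to $\bar u$ and $u^\varepsilon$. The difference of the drifts is $(c_N-L^2c_\rho\chi)(\sigma'\sigma)(u^\varepsilon)$, so
$$\|u^\varepsilon-\bar u\|_U\le C\Big(2^{-2\eta N}+2^{10\eta N}\varepsilon^{\eta/8}+2^{8\eta N}(2^N\varepsilon)^{1/2}\Big).$$
Choosing $2^N$ comparable to $\varepsilon^{-1/96}$ gives the bound $C\varepsilon^{\eta/48}$. ∎

**Remark (rougher data).** Let $\phi,\psi\in C^\alpha$ be deterministic. The moment computation in (b) shows that $|\Delta_nh\bullet W|_U$ is $O(2^{-\alpha n})$ in every $L^q(\Omega)$. So $h\in\mathcal B(W)$ almost surely. By conditioning, Theorem 4 also covers Brownian data independent of the noise, with a null set that now depends on the data.

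## 6. Unbounded coefficients and sharpness

### Proof of Corollary 2

We first define local solutions. Let $z^*$ be a dyadic point in a diamond. The problem *stopped at $z^*$* has noise $W(\cdot\wedge z^*)$, datum $h(\cdot\wedge z^*)$, and drift multiplied by $1_{[0,z^*)}$.

The stopped noise is regular. Indeed, the intersection of a dyadic rectangle with $[0,z^*)$ is a union of boundedly many dyadic rectangles, and the right sides of (2.1) are increasing in the volume up to a constant. Also, stopping a function in $\mathcal B(W)$ gives a function in $\mathcal B(W(\cdot\wedge z^*))$.

A continuous $u$ is a *pathwise solution on $[0,t_0)$* if $u(\cdot\wedge z^*)$ solves the stopped problem in the latter space whenever $z^*$ is a dyadic point with time coordinate less than $t_0$.

Two such solutions are bounded on $[0,z^*]$. They therefore solve a common stopped equation with truncated coefficients, and they agree by Theorem 4.

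For an integer $k>\sup|\phi_0|$, choose coefficients as in Theorem 1 that agree with $(\sigma,f)$ on $\{|v|\le k\}$. Let $u^{[k]}$ be the corresponding global solution, and let $t_k>0$ be the first time at which $\sup_X|u^{[k]}|$ reaches $k$.

Suppose that $z^*$ has time coordinate less than $t_k$. For large $n$, the Riemann sums of the stopped problem only use points where $|u^{[k]}|<k$. So $u^{[k]}$ solves the original equation on $[0,t_k)$. By uniqueness, these solutions patch together on $[0,t_{\max})$, where $t_{\max}=\lim t_k$. If $t_{\max}<\infty$, the solution reaches every level $k$, so it is unbounded and cannot be continued.

On a compact interval before $t_{\max}$, the solution stays strictly below some level $k$. By Theorem 1, so do the solutions of the truncated equation with nearby data. These therefore solve the original equation, and the Lipschitz bound carries over. The same argument, applied to $\bar u$ and $u^\varepsilon$, gives (c). The local Itô–Walsh solution is obtained by patching the same truncated equations, which gives (b). ∎

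### Proof of Proposition 3

Take $L=1$. After an affine change of variable, the free wave is $h=\phi(x)$. First let $\sigma(v)=v$.

For a dyadic interval $I\subset[\frac12,1)$, let $\Lambda_I$ be the tent function of height one supported on $\bar I$. Let $v_I$ be the Itô–Walsh solution with $h=\Lambda_I(x)$, and put $V_I=v_I(1,1)$. Since $\Lambda_I(1)=0$ and $\mathbb Ev_I=\Lambda_I$, the Itô isometry gives
$$\mathbb EV_I^2=\tfrac12\int\chi\,\mathbb Ev_I^2\ge\tfrac12\int\chi\,\Lambda_I^2\ge c|I| .$$
Let $m(t)$ be the supremum of $\|v_I(z)-\Lambda_I(x)\|_{L^4(\Omega)}^2$ over points with time coordinate at most $t$. The Burkholder–Davis–Gundy inequality gives $m(t)\le C|I|+C\int_0^tm$. By Gronwall's lemma, $\|V_I\|_{L^4}\le C|I|^{1/2}$. Hölder's inequality then gives $\mathbb E|V_I|\ge c|I|^{1/2}$.

Put
$$Y_k=\sum_{n=1}^k\frac{2^{-n/2}}n\sum_{|I|=2^{-n}}|V_I| .$$
For $k\ge2$ we have $\mathbb EY_k\ge c\log k$ and $\|Y_k\|_{L^2}\le C\log k$. The sequence $Y_k$ is increasing, so the Paley–Zygmund inequality shows that $Y_k\to\infty$ with positive probability.

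For any choice of signs, $\varphi_n=2^{-n/2}\sum_{|I|=2^{-n}}\pm\Lambda_I$ satisfies $|\varphi_n|\le2^{-n/2}$ and $|\varphi_n'|\le C2^{n/2}$. It follows that
$$|\langle\varphi_n,\varphi_{n'}\rangle_{H^{1/2}}|\le C2^{-|n-n'|/2},\qquad\sum_n|\varphi_n(a)-\varphi_n(b)|\le C|a-b|^{1/2}.$$
So the functions $\phi=\sum_{n\le k}\varphi_n/n$, over all $k$ and all signs, form a bounded subset of $H^{1/2}\cap C^{1/2}$.

Any version of the solution map is almost surely linear over $\mathbb Q$ on the countable set of rational combinations of tents. Choosing the signs of the $V_I$ gives $u^\phi(1,1)=Y_k$. On the event $Y_k\to\infty$, the map is therefore not continuous at $0$ on this countable set.

Finally, suppose only that $\sigma(v)=v$ for $|v|\le a$. By local uniqueness for the Itô equation, for each of the countably many data, $u^\phi$ almost surely equals the linear solution on the event $\sup_{\Diamond_1}|u^\phi|<a$. Almost sure continuity at $0$ would therefore imply the same for the linear equation on this set, which is false. ∎
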